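\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{thmA}{Theorem A}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\subs}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}
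\title{IP constellations and combinatorial lines in $\PP^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the IP Szemer\'edi theorem of Furstenberg and Katznelson for relatively dense sets $A$ of $d$-tuples of primes up to $N$, with no general position assumption. In particular, $A$ contains a copy $x+te$ of any finite set $e\subs\Z^d$ with $t$ in any prescribed IP set $T$, provided that $Te\subs[-N,N]^d$ and $|T|\geq\exp((\log\log N)^C)$. We also prove a density Hales--Jewett theorem in $\PP^d$, and find the threshold for how few digits, and how short a block of final digits, need to vary. Each of these thresholds is best possible apart from the value of the constant $C$ in it.
\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Background}
A constellation of shape $e\subs\Z^d$ is a set $x+te$ with $t\neq0$. Extending the theorem of Green and Tao \cite{GT}, Cook and Magyar \cite{CM} found constellations in every subset of $\PP^d$ of positive relative upper density, for shapes in general position, that is, with no two points sharing a coordinate. This hypothesis was removed by Tao and Ziegler \cite{TZ1}, by Cook, Magyar and Titichetrakun \cite{CMT}, and by Fox and Zhao \cite{FZ}.

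Later work places restrictions on $t$. Le and L\^e \cite{LL} take $t$ to be a shifted prime. For shapes in general position, Lott, Magyar, Petridis and Pintz \cite{LMPP} obtain $t\leq(\log N)^C$, and also treat polynomial patterns. For $d=1$ this bound is due to Tao and Ziegler \cite{TZ2}, and Shao \cite{S} has obtained the exponent $k2^{k-3}+\eps$ for progressions of length $k$.

Much more is known for dense subsets of $\Z^d$. By the IP Szemer\'edi theorem \cite{FK1}, one may take $t$ among the finite sums of any given sequence, and the different points of the configuration may even move along unrelated sequences. The density Hales--Jewett theorem \cite{FK2} is stronger still. We prove analogues of both theorems in $\PP^d$. The closest earlier work we know of is in dimension one. Han, Rahimi and Yang \cite{HRY} study three-term progressions of primes whose difference has restricted digits. Huang \cite{H} combines the density Hales--Jewett theorem, over an alphabet of digit blocks, with a transference argument to find progressions in dense sets of primes with a missing digit.

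There are three obstacles. Points with a common coordinate carry a common sieve weight. An IP set has no approximate translation invariance, which is what normally controls products of dual functions. Finally, an IP set may be badly distributed modulo all the primes up to about $\log N$, and these are too many for the $W$-trick. The last obstacle affects the answer, as Proposition \ref{sharp}(ii) shows.

\subsection{Main Results.}
Let $\PP_N$ be the set of primes up to $N$, and call $A\subs\PP_N^d$ \emph{$\de$-dense} if $|A|\geq\de|\PP_N|^d$. We write $[r]=\{1,\ldots,r\}$, and $\pi_i$ for the $i$-th coordinate. A finite sequence of integers is \emph{dissociated} if its subset sums are distinct.

\begin{thm}\label{IP}
Let $d\geq1$, $k\geq2$ and $\de>0$. There is a constant $C$ such that the following holds for $N\geq N_0(d,k,\de)$. Let $v_{s,j}\in\Z^d$, for $s\in[k]$ and $j\in[r]$, satisfy $\sum_j|v_{s,j}|_\infty\leq N$ for each $s$. Assume that either
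\begin{enumerate}
\item[(a)] $r\geq(\log N)^C$, or
\item[(b)] $r\geq(\log\log N)^C$, and each sequence $(\pi_i(v_{s,j}-v_{s',j}))_{j\in[r]}$ is dissociated or identically zero.
\end{enumerate}
Then for every $\de$-dense $A\subs\PP_N^d$ there are $x\in\Z^d$ and a nonempty $I\subs[r]$ such that
\[x+\sum_{j\in I}v_{s,j}\in A\qquad\text{for all }s\in[k].\]
\end{thm}

The \emph{IP set} $\FS(a_j)$ generated by a finite or infinite sequence of positive integers consists of the sums $\sum_{j\in I}a_j$ over nonempty finite sets $I$.

\begin{cor}\label{dil}
There is $C=C(d,k,\de)$ with the following property for large $N$. Let $e\subs\Z^d$ have $k$ points, and let $T$ be a finite IP set with $Te\subs[-N,N]^d$ and $|T|\geq\exp((\log\log N)^C)$. Then every $\de$-dense $A\subs\PP_N^d$ contains a constellation $x+te$ with $t\in T$.

If $T$ is an infinite IP set and $\log|T\cap[N]|$ grows faster than every power of $\log\log N$, then every $A\subs\PP^d$ of positive relative upper density contains infinitely many constellations of any given finite shape with $t\in T$.
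\end{cor}

For example, $t$ may be required to be a sum of distinct factorials, or of distinct numbers $10^{j^2}$.

A \emph{combinatorial line} in $\Gamma^n$ is obtained by fixing the letters outside a nonempty \emph{wildcard set} $I$, and placing one common letter, which runs through $\Gamma$, at all positions of $I$. Base $q$ expansion identifies $\{0,\ldots,q^n-1\}^d$ with the words of length $n$ over $\{0,\ldots,q-1\}^d$. A line is then a constellation
\[x+t\,\{0,\ldots,q-1\}^d,\qquad t=\sum_{j\in I}q^j,\]
where every coordinate of $x$ has the digit $0$ at the positions in $I$.

\begin{thm}\label{HJ}
Let $d\geq1$, $q\geq2$ and $\de>0$. There is a constant $C$ such that the following holds for large $n$. Let $N=q^n$, $2\leq H\leq n$, and suppose that
\begin{equation}\label{thr}
\min(r,\sqrt H)\,\log H\geq C\log n.
\end{equation}
Then every $\de$-dense $A\subs\PP_N^d$ contains a combinatorial line with $|I|\leq r$ and $I\subs\{0,\ldots,H-1\}$.
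\end{thm}

Thus a bounded number of wildcards is enough. Alternatively, all wildcards can be placed among the last $O((\log n/\log\log n)^2)$ digits. In each of the above results only the value of $C$ can be improved.

\begin{prop}\label{sharp}
Let $\de<1$ and $\eps>0$, let $N$ be large, and put $W=\prod_{p\leq(\log N)/10}p$. Let $e=\{(s,\ldots,s):0\leq s<k\}$. In each of the following two cases, some $\de$-dense subset of $\PP_N^d$ contains no $x+te$ with $t\in\FS(a_1,\ldots,a_r)$:
\begin{enumerate}
\item[(i)] $a_j=1$ and $r\leq(\log N)^{d(k-1)-\eps}$;
\item[(ii)] $a_j=1+2^jW$ and $r\leq(\log\log N)^{d(k-1)-\eps}$. This sequence is dissociated and has sum at most $\sqrt N$.
\end{enumerate}
Moreover, there is $c=c(q,\de)>0$ such that the conclusion of Theorem \ref{HJ} fails whenever $n$ is large and $\min(r,\sqrt H)\log H\leq c\log n$.
\end{prop}

\noindent\textbf{Remarks:} One might guess that $|T|\geq(\log N)^C$ suffices in Corollary \ref{dil}. Part (ii) disproves this as soon as $d(k-1)\geq2$.

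We do not determine the best constants $C$, and ours depend on $\de$. In particular, when $a_j=1$ and $e$ is a fixed shape in general position, we do not improve the exponents of \cite{LMPP,S}, which are independent of $\de$.

Theorem \ref{HJ} cannot follow from the size of $A$ alone. Prescribing the digit sum of one coordinate gives a line-free set of density $\gg n^{-1/2}$, which is larger than that of $\PP_N^d$.

\medskip
The only deep result we use is the following.

\begin{thmA}[Furstenberg--Katznelson \cite{FK2}; see also \cite{P}]
For every finite set $\Gamma$ and every $\de>0$ there is an $M$ such that every subset of $\Gamma^M$ of density at least $\de$ contains a combinatorial line.
\end{thmA}

\subsection{Pseudo-random Measures, Frames, and Transference}
Let $G$ be a finite abelian group with a subgroup $G_0$. By a \emph{density} we mean a $G_0$-invariant function $G\to[0,\infty)$ of mean one. The parameters below satisfy $K\in\N$, $0<\eta<1$ and $Y\geq1/\eta$.

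\begin{defin}
A function $\nu:G\to[0,\infty)$ is \emph{$(K,\eta,Y)$-pseudo-random} if, for all $l\leq K$ and $h_1,\ldots,h_l\in G$, the average
\[\EE(\nu(h_1+y)\cdots\nu(h_l+y):\ y\in G_0)\]
is at most $Y$, and is within $\eta$ of $1$ when the $h_j$ are distinct.
\end{defin}

Next we describe a random copy of a Hales--Jewett cube in $G^d$. A \emph{frame} of length $L$ over a finite alphabet $\Sigma$ consists of the following data:
\begin{itemize}
\item independent, finitely valued random variables $\xi=(\xi_\al)_{\al\in\cA}$, indexed by a set $\cA$ of $L$ \emph{atoms};
\item elements $\tau_{i,\al}(\xi_\al,a)\in G$, for $i\in[d]$, $\al\in\cA$ and $a\in\Sigma$;
\item densities $\kappa_i(\xi,\cdot)$, for $i\in[d]$.
\end{itemize}
Given $\xi$, choose $z_1,\ldots,z_d\in G$ independently with these densities. For $\si\in\Sigma^\cA$ put
\[T_i(\xi,\si)=\sum_\al\tau_{i,\al}(\xi_\al,\si(\al)),\qquad X_i(\si)=z_i+T_i(\xi,\si),\]
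and let $\kappa_{i,\si}(\xi,\cdot)$ be the density of $X_i(\si)$ given $\xi$. The frame sends a word $(\si_1,\ldots,\si_d)\in(\Sigma^d)^\cA$ to the random point $(X_1(\si_1),\ldots,X_d(\si_d))$.

\begin{defin}
A frame is \emph{$(K,\eta,Y)$-regular}, with reference density $\rho$, if
\begin{enumerate}
\item[(F1)] $\kappa_i\leq Y$ for all $i$;
\item[(F2)] $\Pr(\tau_{i,\al}(\xi_\al,a)-\tau_{i,\al}(\xi_\al,a')=h)\leq Y^{-1/\eta}$ for all $i$, $\al$, $a\neq a'$ and $h\in G$;
\item[(F3)] for any $D\leq K$ pairs $(i_l,\si_l)$, not necessarily distinct,
\[\EE_{x\in G^D}\Big|\EE_\xi\prod_{l=1}^D\kappa_{i_l,\si_l}(\xi,x_l)-\prod_{l=1}^D\rho(x_l)\Big|\leq\eta.\]
\end{enumerate}
\end{defin}

Let $\la$ be the measure on $G$ which gives mass $\rho(x)\nu(x)/|G|$ to $x$. Its total mass is within $\eta$ of $1$. Both main theorems follow from the next one.

\begin{thm}\label{finite}
For every finite alphabet $\Gamma$ with $|\Gamma|\geq2$, every $d$ and every $\de>0$ there is a $K$, and then for every $\gamma>0$ there are $L$ and $\eta$, with the following property. Let $\nu$ be $(K,\eta,Y)$-pseudo-random, and consider a $(K,\eta,Y)$-regular frame of length $L$ over $\Gamma$. Suppose that
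\[S\subs G,\qquad\la(S)\geq\gamma,\qquad A\subs S^d,\qquad\la^d(A)\geq\de\la(S)^d.\]
Then with positive probability the frame sends some combinatorial line of $(\Gamma^d)^\cA$ into $A$.
\end{thm}

It is essential that $K$ does not depend on $\gamma$, because for the primes $\gamma$ is of order $1/K$.

\subsection{Outline of the Paper.}
Section 2 contains a generalized von Neumann inequality, proved by the densification method of Conlon, Fox and Zhao \cite{CFZ}. Section 3 estimates products of dual functions, using a random choice of atoms in place of translation invariance. Dense models then come from the duality argument of Gowers \cite{G} and of Reingold, Trevisan, Tulsiani and Vadhan \cite{RTTV}.

In Section 4 we prove Theorem \ref{finite} by finding a grid of bounded size in $S^d$ on which $A$ is dense. The idea of sampling such grids is taken from Fox and Zhao \cite{FZ}. They count the grids using asymptotics for linear equations in primes, which are not available here. We then construct the frames for Theorems \ref{IP} and \ref{HJ}, and prove Proposition \ref{sharp}. The sieve estimate is proved in the Appendix.

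\section{The Generalized von Neumann inequality.}

In Sections 2, 3 and 4.1 we are given $\nu$ and a regular frame over an alphabet $\Sigma$, $|\Sigma|\geq2$, both with parameters $(K,\eta,Y)$. We assume that $K$ is large in terms of $d$ and $|\Sigma|$; the value $K=4^{|\Sigma|^{d+1}}$ is enough. Implied constants may depend on $d$, $|\Sigma|$ and $K$. The notation $o(1)$ refers to $\eta\to0$, and is uniform in $G$, $Y$, $\nu$, the frame and its length.

Fix a word $\beta\in(\Sigma^d)^\cA$, and call $\beta(\al)\in\Sigma^d$ the \emph{type} of $\al$. Put $x_i=X_i(\beta_i)$. In the variables $(x,\xi)$ we have
\begin{equation}\label{form}
X_i(\si)=x_i+\sum_{\al:\,\si(\al)\neq\beta_i(\al)}\big(\tau_{i,\al}(\xi_\al,\si(\al))-\tau_{i,\al}(\xi_\al,\beta_i(\al))\big).
\end{equation}
We say that $X_i(\si)$ \emph{involves} the atoms in this sum and \emph{omits} the others.

Let $\Pr_0$ be the product law under which $x$ is uniform on $G^d$ and each $\xi_\al$ has as many independent copies as we need. A \emph{form} is an expression \eqref{form} with one copy selected for each atom involved. Two forms are \emph{distinct} if they differ in $i$, in $\si$, or in this selection. A list of forms is \emph{degenerate} at a point if two of them with the same $i$ take the same value there.

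If two forms with the same $i$ are distinct, then some copy of some $\xi_\al$ enters their difference through an expression as in (F2). Hence for a list of at most $K$ distinct forms $X_j$,
\begin{equation}\label{deg}
\Pr\nolimits_0(\text{the list is degenerate})\ll Y^{-1/\eta}.
\end{equation}
Write $\av\Psi$ for the average of a function $\Psi$ over the translates of $x$ by $G_0^d$. By pseudo-randomness,
\begin{equation}\label{point}
\Big\langle\prod_j\nu(X_j)\Big\rangle\leq Y^d\ \text{ everywhere},\qquad
\Big\langle\prod_j\nu(X_j)\Big\rangle=1+O(\eta)\ \text{ at non-degenerate points}.
\end{equation}

For $\cB\subs\cA$ and $s\geq1$, define $\Pr_{\cB,s}$ by sampling $(x,\xi_\cB)$ from the frame, and then taking $s$ conditionally independent copies of $\xi_{\cA\setminus\cB}$. In statements about this law, $s$ is regarded as fixed.

\begin{lemma}\label{copies}
We have $\EE_{\cB,s}\Psi=\EE_{\cB,s}\av\Psi$ for every $\Psi$, and for every event $\Omega$,
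\begin{equation}\label{dom}
\Pr\nolimits_{\cB,s}(\Omega)\leq Y^{-d-1}+Y^{(2d+1)s}\Pr\nolimits_0(\Omega).
\end{equation}
For at most $K$ distinct forms in these variables, $\EE_{\cB,s}\prod_j\nu(X_j)=1+o(1)$.
\end{lemma}

\begin{proof}
The pair $(x,\xi)$ has a $G_0^d$-invariant density $F\leq Y^d$ with respect to $\Pr_0$. Let $\bar F$ be its average over $\xi_{\cA\setminus\cB}$. Then $\Pr_{\cB,s}$ has the invariant density $F_1\cdots F_s/\bar F^{s-1}$, where $F_j$ is $F$ evaluated at the $j$-th copy. The event $\bar F<Y^{-d-1}$ has probability at most $Y^{-d-1}$, and outside it the density is at most $Y^{(2d+1)s}$. This proves the first two claims. The last follows from \eqref{deg}--\eqref{dom} and $Y\geq1/\eta$.
\end{proof}

Since the density $F$ can be large, the next lemma is proved by bounding an exceptional set rather than an average.

\begin{lemma}\label{box}
Let $X_0,\ldots,X_l$ be distinct forms in the variables of $\Pr_{\cB,s}$, and let $\al_1,\ldots,\al_n\in\cB$ be distinct atoms, where $(l+1)2^n\leq K$. Suppose that $X_0$ involves all of these atoms and that every other $X_j$ omits at least one. Let
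\[\Psi=(\nu(X_0)-1)\,f_1\cdots f_l\,\Phi.\]
Here $|f_j|\leq1+\nu(X_j)$, and $f_j$ does not depend on $\xi_{\al_t}$ when $X_j$ omits $\al_t$. The function $\Phi$ is a product of functions bounded by $1$, each independent of at least one $\xi_{\al_t}$. Then $\EE_{\cB,s}\Psi=o(1)$.
\end{lemma}

\begin{proof}
We have $|\av\Psi|\ll Y^d$. By Lemma \ref{copies} it suffices to show that for fixed $\eps>0$ and small $\eta$,
\begin{equation}\label{ld}
\Pr\nolimits_0(|\av\Psi|>\eps)\leq Y^{-1/\eps}.
\end{equation}

Let $\Psi_0=\pm\Psi$. For $t=1,\ldots,n$, write $\Psi_{t-1}=UV$, where $U$ collects the factors attached to forms omitting $\al_t$, together with the remaining factors from $\Phi$ that are independent of $\xi_{\al_t}$. Then $|U|\leq U^*$, where $U^*$ is the product of $1+\nu$ over those forms. Put $\Psi_t=U^*VV'$, where $V'$ is $V$ evaluated at a new copy of $\xi_{\al_t}$.

The forms occurring in $\Psi_t$ are distinct, and there are at most $K$ of them. So for some $C_1=O(1)$ we have $|\av{\Psi_t}|\leq C_1Y^d$ everywhere, while $|\av{\Psi_t}|\leq C_1$ and $\av{U^*}\leq C_1$ wherever the respective lists are non-degenerate. The last function $\Psi_n$ is a product of $2^n$ factors $\nu-1$ and some factors $1+\nu$. Expanding it gives $\av{\Psi_n}=O(\eta)$ at non-degenerate points.

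Set $\eps_0=\eps$ and $\eps_t=\eps_{t-1}^2/(2C_1)$. Let $\Omega_t$ be the event that the list for $\Psi_t$ is non-degenerate and $\av{\Psi_t}>\eps_t$. This event is $G_0^d$-invariant, and $\Omega_n$ is empty if $\eta$ is small.

Fix the coset of $x$ and all other variables except $\xi_{\al_t}$. Let $B$ be the resulting section of $\Omega_{t-1}$, and let $\omega$ be its probability. If $\omega>0$ then $\av{U^*}\leq C_1$, and the Cauchy--Schwarz inequality gives
\[(\eps_{t-1}\omega)^2\leq\big\langle U\,\EE_{\xi_{\al_t}}\1_BV\big\rangle^2
\leq C_1\,\EE_{\xi_{\al_t},\xi'_{\al_t}}\1_B(\xi_{\al_t})\1_B(\xi'_{\al_t})\av{\Psi_t}.\]
The pairs with $\av{\Psi_t}\leq\eps_t$ contribute at most half of the left side. Averaging over the fixed variables and using \eqref{deg}, we obtain
\[\Pr\nolimits_0(\Omega_{t-1})^2\ll_\eps\Pr\nolimits_0(\Omega_t)+Y^{d-1/\eta}.\]
Thus $\Pr_0(\Omega_0)\ll_\eps Y^{(d-1/\eta)/2^n}$, which implies \eqref{ld}.
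\end{proof}

For $\La\subs\cA$, $i\in[d]$ and $a\in\Sigma$, a \emph{$(\La,i,a)$-test} is a product
\[\Phi(x,\xi)=\prod_{b\in\Sigma^d:\ b_i\neq a}\phi_b(x,\xi),\]
where $|\phi_b|\leq1$, and $\phi_b$ does not depend on $\xi_\al$ for any $\al\in\La$ of type $b$. Put $\|F\|_{\La,i,a}=\sup_\Phi|\EE F\Phi|$, the supremum being over these tests.

Consider a combinatorial line in $(\Sigma^d)^\cA$ with wildcard set $\La$. Its image is a product set, with points
\begin{equation}\label{grid}
X_\ba=(X_{1,a_1},\ldots,X_{d,a_d}),\qquad\ba\in\Sigma^d.
\end{equation}
Here $X_{i,a}$ is $X_i$ evaluated at the $i$-th component of the line, with the letter $a$ placed on $\La$.

\begin{prop}[Generalized von Neumann inequality]\label{neumann}
Suppose that $\La$ contains atoms of every type. For each $(i,a)$ let $F_{i,a}(x,\xi)$ satisfy $|F_{i,a}|\leq1+\nu(X_{i,a})$, and be independent of $\xi_\al$ for every $\al\in\La$ omitted by $X_{i,a}$. Then
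\[\Big|\EE\prod_{i,a}F_{i,a}\Big|\ll\min_{i,a}\|F_{i,a}\|_{\La,i,a}^{2^{-d|\Sigma|}}+o(1).\]
\end{prop}

\begin{proof}
Write $\iota$ for a pair $(i,a)$. If $(i,a)\neq(i',a')$, there is a type $b$ with $b_i\neq a$ and $b_{i'}=a'$. Consequently:
\begin{itemize}
\item[$(*)$] for $\iota\neq\iota'$, the atoms of $\La$ of some type are involved in $X_\iota$ and omitted by $X_{\iota'}$.
\end{itemize}
Fix $\iota_0$, and write $\|F_{\iota_0}\|$ for its norm, which is $O(1)$. Let $n$ be the number of $\iota\neq\iota_0$ for which $F_\iota$ is not bounded by $1$. We prove the bound $O(\|F_{\iota_0}\|^{2^{-n}})+o(1)$ by induction on $n$. If $n=0$, then $\prod_{\iota\neq\iota_0}F_\iota$ is a test by $(*)$.

Otherwise choose such an index $\iota_1$, and let $\cA\setminus\cB$ be the set of atoms of $\La$ omitted by $X_{\iota_1}$. Put
\[D=\EE\Big(\prod_{\iota\neq\iota_1}F_\iota\ \Big|\ x,\xi_\cB\Big),\qquad
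D^*=\EE\Big(\prod_{\iota\neq\iota_1}(1+\nu(X_\iota))\ \Big|\ x,\xi_\cB\Big).\]
By $(*)$, the two copies of each $X_\iota$, $\iota\neq\iota_1$, under $\Pr_{\cB,2}$ are distinct forms. Lemma \ref{copies} therefore gives $\EE(D^*-c_0)^2=o(1)$, where $c_0=2^{d|\Sigma|-1}$.

Next apply Lemma \ref{box} with $s=2$, $X_0=X_{\iota_1}$, and one atom of each type occurring in $\La\cap\cB$. Its hypotheses hold by $(*)$, and it gives $\EE(\nu(X_{\iota_1})-1)D^2=o(1)$. Hence
\[\Big|\EE\prod_\iota F_\iota\Big|^2=|\EE F_{\iota_1}D|^2\ll\EE(1+\nu(X_{\iota_1}))D^2=2\EE D^2+o(1).\]
Let $D'$ be $D$ truncated to $[-c_0,c_0]$. Since $|D|\leq D^*$,
\[\EE D^2\leq\EE DD'+\EE D^*(D^*-c_0)_+=\EE DD'+o(1).\]
Finally, $c_0^{-1}\EE DD'$ is the original average with $F_{\iota_1}$ replaced by $D'/c_0$, which is bounded by $1$. The induction hypothesis applies to it.
\end{proof}

\section{The dual function estimate.}

Call $\si\in\Sigma^\cA$ \emph{$L_1$-rich} if, for every letter $a$ occurring in $\si$, the set $\si^{-1}(a)$ contains at least $L_1$ atoms of each type. Fix such a word, a coordinate $i$, and $M\geq1$. Write $X=X_i(\si)$, and let $\cB$ be the set of atoms it involves.

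For a letter $a$ of $\si$ and $1/M\leq\theta\leq1$, let $\La(a,\theta)$ be the random set which contains each atom of $\si^{-1}(a)$ independently with probability $\theta$. A \emph{dual function} is a function
\[\cD=\EE(U\mid x,\xi_\cB),\qquad U(x,\xi)=\EE_{\La\sim\La(a,\theta)}\Phi_\La(x,\xi),\]
where each $\Phi_\La$ is a $(\La,i,a)$-test.

\begin{prop}\label{dual}
For fixed $s\geq1$ and any dual functions $\cD_1,\ldots,\cD_s$,
\[\EE(\nu(X)-1)\cD_1\cdots\cD_s=O_{M,s}(L_1^{-1/2})+o(1).\]
\end{prop}

\begin{proof}
For each letter $a$ of $\si$ and each type $b$ with $b_i\neq a$, choose an atom $\al(a,b)\in\si^{-1}(a)$ of type $b$, uniformly and independently. These are at most $|\Sigma|^{d+1}$ distinct atoms, and all lie in $\cB$.

For $U$ as above, let $U^\al$ be the same average with $\La$ conditioned to contain $\al(a,b)$ for every such $b$. Then
\[U^\al-U=\EE_\La\Phi_\La R_\al(\La),\qquad R_\al(\La)=\prod_{b:\,b_i\neq a}\frac{\1_{\al(a,b)\in\La}}{\theta}-1.\]
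We have $\EE_\La R_\al R_{\al'}=\theta^{-n}-1$, where $n$ is the number of $b$ with $\al(a,b)=\al'(a,b)$. For independent $\al,\al'$ this vanishes except with probability $O(1/L_1)$. Fix $(x,\xi)$, and let $\epsilon_\al$ be the sign of $U^\al-U$. Then
\[\EE_\al|U^\al-U|\leq\big(\EE_\La(\EE_\al\epsilon_\al R_\al)^2\big)^{1/2}\ll_M L_1^{-1/2}.\]

The average in the proposition equals $\EE_{\cB,s}(\nu(X)-1)U_1\cdots U_s$, with $U_j$ evaluated at the $j$-th copy. The last estimate holds pointwise, so replacing every $U_j$ by $U_j^\al$ and averaging over $\al$ costs $O_{M,s}(L_1^{-1/2})$. For fixed $\al$, the product $U_1^\al\cdots U_s^\al$ is an average of products of functions bounded by $1$, each independent of some $\xi_{\al(a,b)}$. Lemma \ref{box} with $l=0$ completes the proof.
\end{proof}

The number of atoms used above does not depend on $s$ or $M$. This is why $K$ is independent of $\gamma$ in Theorem \ref{finite}.

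\begin{prop}\label{model}
Let $L_1$ be large and $\eta$ small in terms of $M$, $Q$ and $\eps$. Let $f^1,\ldots,f^Q\geq0$ be functions of $X$ with $\sum_cf^c\leq\nu(X)$. Then there are functions $g^1,\ldots,g^Q\geq0$ of $(x,\xi_\cB)$ with $\sum_cg^c\leq1$ such that
\[\EE_{\La\sim\La(a,\theta)}\|f^c-g^c\|_{\La,i,a}\leq\eps\]
for every $c$, every letter $a$ of $\si$, and every $\theta\in[1/M,1]$.
\end{prop}

\begin{proof}
Let $\mathcal T$ be the closed convex hull of the dual functions. It contains $0$, and Proposition \ref{dual} extends to it by multilinearity. Given $T^1,\ldots,T^Q\in\mathcal T$, we can choose $g$ as in the statement with $\sum_cg^cT^c=\max(0,T^1,\ldots,T^Q)$. Then
\[\sum_c\EE(f^c-g^c)T^c\leq\EE(\nu(X)-1)\max(0,T^1,\ldots,T^Q).\]
Approximate the maximum on $[-1,1]^Q$ by a polynomial to within $\eps/6$. Proposition \ref{dual} and the estimate $\EE\nu(X)=1+o(1)$ show that the right side is at most $\eps$.

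By the minimax theorem, one choice of $g$ makes the left side at most $\eps$ for all $T^1,\ldots,T^Q\in\mathcal T$. Take all but one of them to be zero, and form the remaining one from tests $\Phi_\La$ with $\EE(f^c-g^c)\Phi_\La=\|f^c-g^c\|_{\La,i,a}$.
\end{proof}

\section{Proof of the main results.}

\subsection{Proof of Theorem \ref{finite}.}
We first find the distribution of one point of a weighted grid. We allow the coordinates to be repeated.

\begin{lemma}\label{marg}
Fix a line, and pairs $(i_l,a_l)$ for $1\leq l\leq D$, where $D\leq d2^{d-1}$. Given $\xi$, choose $z^{(l)}$ independently with densities $\kappa_{i_l}(\xi,\cdot)$, and let $X^{(l)}_a$ be $X_{i_l,a}$ computed from $z^{(l)}$. Then for $|\phi|\leq1$,
\[\EE\,\phi(X^{(1)}_{a_1},\ldots,X^{(D)}_{a_D})\prod_{l=1}^D\prod_{a\in\Sigma}\nu(X^{(l)}_a)=\int\phi\,d\la^D+o(1).\]
The same holds if only the weights with $a=a_l$ are kept.
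\end{lemma}

\begin{proof}
Put $x_l=X^{(l)}_{a_l}$. The function inside the absolute value in (F3) is $G_0^D$-invariant, and $\nu$ has mean at most $2$ on each coset. This gives the last assertion.

Lemma \ref{copies} uses only (F1) and (F2), so it applies in dimension $D$ with base point $(x_l)$, $\cB=\emptyset$ and $s=2$. If $Z$ is the product of the weights with $a\neq a_l$, it gives
\[\EE\,(\EE(Z\mid x)-1)^2\prod_l\nu(x_l)=o(1).\]
By the Cauchy--Schwarz inequality we may therefore replace $Z$ by $1$.
\end{proof}

For a line with image \eqref{grid} and a set $E\subs G^d$, put
\[V_E=\prod_{i,a}\nu(X_{i,a})\prod_{\ba\in\Sigma^d}\1_E(X_\ba).\]

\begin{lemma}\label{count}
For every $\de_1>0$ there is $c_1>0$, and then for every $Q$ there is $L_0$, such that the following holds for frames of length $|\Sigma|^dL_0$ and sufficiently small $\eta$. Let $S_1,\ldots,S_Q\subs G$ be disjoint, and let $E$ be a union of products $S_{c(1)}\times\cdots\times S_{c(d)}$ with $\la^d(E)\geq\de_1$. Then $\EE V_E\geq c_1$ for some line.
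\end{lemma}

\begin{proof}
Choose $\beta$ so that there are $L_0$ atoms of each type. Let $M$ be given by Theorem A for the alphabet $\Sigma^d$ and density $\de_1/4$, and set
\[c_1=\frac{\de_1}{8(|\Sigma|^d+1)^M}.\]
Put $f^c_{i,\si}=(\nu\1_{S_c})(X_i(\si))$. For $L_1$-rich $\si$, let $g^c_{i,\si}$ be given by Proposition \ref{model}, with $\eps$ small in terms of $Q$ and $c_1$.

Let $j:\cA\to[M]$ be a uniformly random map. Call it balanced if each fibre has at least $L_1$ atoms of each type. For large $L_0$ this has probability at least $1/2$. Let $\EE'$ denote the average over balanced $j$. For such $j$, every $v\in\Sigma^M$ gives a rich word $v\circ j$. A line in $(\Sigma^d)^M$ with wildcard set $I$ gives a line with wildcard set $j^{-1}(I)$, and this set contains atoms of all types.

Suppose that $\emptyset\neq I\subs v^{-1}(a)$. For uniform $j$, conditioned on $v\circ j=\si$, the set $j^{-1}(I)$ has the law $\La(a,|I|/|v^{-1}(a)|)$. Hence
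\[\EE'\|f^c_{i,v\circ j}-g^c_{i,v\circ j}\|_{j^{-1}(I),i,a}\leq2\eps.\]
Consider a line in $(\Sigma^d)^M$ with components $v_{i,a}$, a set $\Pi\subs[d]\times\Sigma$, and colours $c(i,a)\in[Q]$. Replacing one factor at a time and using Proposition \ref{neumann}, we get
\begin{equation}\label{fg}
\EE'\,\EE\prod_{(i,a)\in\Pi}f^{c(i,a)}_{i,v_{i,a}\circ j}
=\EE'\,\EE\prod_{(i,a)\in\Pi}g^{c(i,a)}_{i,v_{i,a}\circ j}+O(\eps^{2^{-d|\Sigma|}})+o(1).
\end{equation}

Given $(j,x,\xi)$, colour the pairs $(i,v)\in[d]\times\Sigma^M$ independently, assigning the colour $c$ with probability $g^c_{i,v\circ j}(x,\xi)$, and no colour with the remaining probability. Let $\mathcal E\subs(\Sigma^d)^M$ consist of those $(v_1,\ldots,v_d)$ for which the colours of $(1,v_1),\ldots,(d,v_d)$ specify one of the products making up $E$.

Every word lies on a line. Apply \eqref{fg} with $\Pi$ consisting of the $d$ components of that word, and sum over colours. By the last assertion of Lemma \ref{marg}, each word belongs to $\mathcal E$ with probability at least $\de_1/2$. So with probability at least $\de_1/4$ the set $\mathcal E$ has density at least $\de_1/4$, and then it contains a line. Some fixed line is therefore contained in $\mathcal E$ with probability at least $2c_1$.

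This probability is a sum of at most $Q^{d|\Sigma|}$ averages of the kind on the right of \eqref{fg}, with $\Pi=[d]\times\Sigma$. The corresponding sum on the left is $\EE'\EE V_E$. It is at least $c_1$ if $\eps$ and $\eta$ are small, and it remains to fix a suitable $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $m$ be given by Theorem A for $\Gamma^d$ and density $\de/4$, and put $\Sigma=\Gamma^m$. This determines $K$. Group the atoms into $m$-tuples and add the corresponding $\tau$'s. This turns a regular frame over $\Gamma$ into a regular frame over $\Sigma$ with the same parameters. Let $c_1$ be given by Lemma \ref{count} for $\de_1=\de\gamma^d/2$.

For $h:G^d\to\R$ put
\[\|h\|_\square=\sup_{|\phi_i|\leq1}\Big|\int h(x)\phi_1(x_1)\cdots\phi_d(x_d)\,d\la^d\Big|.\]
We use the standard strong regularity decomposition. Given $\eps_1>0$ and $\psi:\N\to(0,1)$, there is a partition $\mathcal P$ of $S$ into $Q\leq Q_0(d,\eps_1,\psi)$ cells such that
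\begin{equation}\label{reg}
\1_A=f+f'+h,\qquad f=\EE(\1_A\mid\mathcal P^d),\qquad\int|f'|\,d\la^d\leq\eps_1,\qquad\|h\|_\square\leq\psi(Q).
\end{equation}
All three functions are bounded by $1$ and vanish outside $S^d$.

To recall the proof, suppose that $\|\1_A-\EE(\1_A\mid\mathcal P^d)\|_\square>\eps$. Refining $\mathcal P$ by $d$ extremal $\pm1$-valued functions raises the energy $\int\EE(\1_A\mid\mathcal P^d)^2d\la^d$ by $\gg\eps^2$. So a partition with $Q$ cells has a refinement of bounded size for which this norm is at most $\psi(Q)$. Repeat this until two successive energies differ by at most $2^{-d}\eps_1^2$, and let $f'$ be the difference of the two conditional expectations.

Let $E=\{f\geq\de/2\}$, so that $\la^d(E)\geq\de_1$. Apply Lemma \ref{count} with $Q_0$ cells, some possibly empty. This fixes $L=m|\Sigma|^dL_0$, and gives a line with $\EE V_E\geq c_1$. For each $\ba\in\Sigma^d$, the definition of $E$ and Lemma \ref{marg} give
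\begin{equation}\label{two}
\EE V_Ef(X_\ba)\geq\frac\de2\,\EE V_E,\qquad|\EE V_Ef'(X_\ba)|\leq\eps_1+o(1).
\end{equation}
We claim that also
\begin{equation}\label{three}
|\EE V_Eh(X_\ba)|\ll Q^{d|\Sigma|}(\psi(Q)+o(1))^{2^{-d}}.
\end{equation}

Define measures $\la_{i,\xi}$ on $G$ by
\[\int\phi\,d\la_{i,\xi}=\EE\Big(\phi(X_{i,a_i})\prod_{a\in\Sigma}\nu(X_{i,a})\ \Big|\ \xi\Big),\]
and let $Z_i(\xi)$ be their masses. Split $V_E$ into at most $Q^{d|\Sigma|}$ terms according to the cells containing the $X_{i,a}$. Given $\xi$, each $X_{i,a}$ is determined by $X_{i,a_i}$, and different coordinates are independent. So each term contributes
\[\EE_\xi\int h(x)\prod_i\phi_{i,\xi}(x_i)\,d\la_{i,\xi}(x_i),\qquad0\leq\phi_{i,\xi}\leq1.\]
Apply the Cauchy--Schwarz inequality $d$ times as in \cite{CHPS}, at step $i$ keeping the variables of the $i$-th coordinate and duplicating all others. This bounds the integral by $(Z_1\cdots Z_d)^{1/2}R(\xi)^{2^{-d}}$, where
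\[R(\xi)=\int\prod_{\omega\in\{0,1\}^d}h(x_1^\omega,\ldots,x_d^\omega)\geq0.\]
Here $x_i^\omega$ and $x_i^{\omega'}$ are the same variable when $\omega$ and $\omega'$ agree outside position $i$. Each of the $2^{d-1}$ variables of coordinate $i$ is integrated against $\la_{i,\xi}$.

By Lemma \ref{marg}, $\EE Z_1\cdots Z_d\ll1$, and $\EE R(\xi)$ is within $o(1)$ of the same integral taken against $\la$. Every factor with $\omega\neq0$ shares at most one variable with the factor $\omega=0$. Fixing all other variables shows that this integral is $O(\|h\|_\square)$. H\"older's inequality now gives \eqref{three}.

Choose $\eps_1$ and $\psi$ in terms of $\de c_1$, and then $\eta$, so that the errors in \eqref{two} and \eqref{three} total at most $\de c_1/4$. This is possible because $c_1$ does not depend on $Q$. Then
\[\EE V_E\1_A(X_\ba)\geq\frac\de4\,\EE V_E>0\qquad\text{for all }\ba\in\Sigma^d.\]
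Thus with positive probability $\{\ba:X_\ba\in A\}$ has density at least $\de/4$ in $\Sigma^d=(\Gamma^d)^m$. It then contains a line, which corresponds to a line of the original frame over $\Gamma$.
\end{proof}

\subsection{The small primes.}\label{small}
The following preparation is common to Theorems \ref{IP} and \ref{HJ}. Take $K$ from Theorem \ref{finite}, applied with density $\de/2$ and with $|\Gamma|=k$ or $q$ respectively. Let
\[W=\prod_{p\leq(\log N)/10}p\leq N^{1/7},\qquad R=N^{1/(10K)}.\]
Put $W'=W$ for Theorem \ref{IP}, and $W'=\operatorname{lcm}(W,q^{\lceil n/2\rceil})$ for Theorem \ref{HJ}. For large $N$ we have $W'\leq N^{2/3}$, and $W'$ has the same prime factors as $W$. Choose a multiple $N'$ of $W'$ in $[3N,4N]$, and let
\[G=\Z/N'\Z,\qquad G_0=W'G,\qquad\rho(x)=\frac W{\varphi(W)}\1_{(x,W)=1}.\]
Fix a smooth real function $\chi$ supported in $[-1,1]$ with $\chi(0)=1$, and put $c_\chi=\int_0^\infty\chi'(y)^2dy$. For $1\leq x\leq N'$ define
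\begin{equation}\label{nu}
\nu(x)=\frac{\varphi(W)\log R}{c_\chi W}\Big(\sum_{l\mid x,\ (l,W)=1}\mu(l)\chi\Big(\frac{\log l}{\log R}\Big)\Big)^2.
\end{equation}
By Proposition \ref{corr} there is $B=B(K)\geq1$ such that, for fixed $\eta$ and large $N$, the function $\nu$ is $(K,\eta,Y)$-pseudo-random for every $Y\geq(\log N)^B$.

Let $S$ be the set of primes in $(R,N]$. Each has $\la$-mass $\log R/(c_\chi N')$, so $\la(S)\geq\gamma$ for some $\gamma=\gamma(K)>0$. Also $A\cap S^d$ has relative measure at least $\de/2$ in $S^d$. Theorem \ref{finite} now supplies $L$ and $\eta$, and it remains to construct a regular frame. From here on, implied constants may depend on $d$, $|\Gamma|$, $K$ and $L$.

Let $w$ be a large constant. In both constructions every $\tau_{i,\al}(\xi_\al,a)$ will be divisible by all primes $p\leq w$. Let $\kappa_i^\circ(\xi,\cdot)$ be the normalized indicator function of
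\[\{z\in G:\ (z+T_i(\xi,\si),W)=1\text{ for all }\si\in\Gamma^\cA\}.\]
One class is excluded modulo each $p\leq w$, and at most $|\Gamma|^L$ modulo each other $p\mid W$. By Mertens' theorem, $\kappa_i^\circ\leq\log N$ for large $N$.

Let $\xi'$ be an independent copy of $\xi$. Call a prime $p\mid W$, $p>w$, a \emph{coincidence} if for some $i$ and some words $\si_1,\ldots,\si_4$,
\[T_i(\xi,\si_1)-T_i(\xi,\si_2)\equiv T_i(\xi',\si_3)-T_i(\xi',\si_4)\not\equiv0\pmod p.\]
Let $Z$ be the sum of $1/p$ over the coincidences.

For densities $\kappa_{i,\si}$ supported on the units modulo $W$, the Cauchy--Schwarz inequality bounds the square of the left side of (F3) by
\begin{equation}\label{chi}
\EE_{\xi,\xi'}\prod_{l=1}^DI_l-1,\qquad I_l=\frac{\varphi(W)}W\,\EE_{x\in G}\,\kappa_{i_l,\si_l}(\xi,x)\kappa_{i_l,\si_l}(\xi',x).
\end{equation}

\begin{lemma}\label{host}
There is $C_0=O(1)$ such that, if $w\geq C_0$ and $\kappa_i=\kappa_i^\circ$, then $\prod_lI_l\leq\exp(C_0/w+C_0Z)$. For any ordering $\prec$ of a set of primes $p>w$ containing all possible coincidences,
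\begin{equation}\label{order}
\EE e^{2C_0Z}-1\ll\sum_p\frac{\Pr(p\text{ is a coincidence})}p\exp\Big(2C_0\sum_{p'\prec p}\frac1{p'}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $U_p$ be the set of residues $T_{i_l}(\xi,\si)-T_{i_l}(\xi,\si_l)$ modulo $p$, as $\si$ varies, and define $U_p'$ in the same way from $\xi'$. Both sets contain $0$. By the Chinese remainder theorem,
\[I_l=\prod_{p\mid W}\frac{(1-|U_p\cup U_p'|/p)(1-1/p)}{(1-|U_p|/p)(1-|U_p'|/p)}.\]
The factors with $p\leq w$ equal $1$. The others equal $1+(|U_p\cap U_p'|-1)/p+O(p^{-2})$, and $|U_p\cap U_p'|=1$ unless $p$ is a coincidence. This proves the first claim. For the second, write $e^{2C_0Z}-1$ as a telescoping sum over the coincidences, taken in the order $\prec$.
\end{proof}

\subsection{Proof of Theorem \ref{IP}.}
Let $\Gamma=[k]$. We take $w$ large, then $C$, and then $N$.

Put $W_0=\prod_{p\leq w}p$. Among any $W_0^{dk}$ indices $j$ there is a nonempty set over which the arrays $(v_{s,j})_s$ sum to zero modulo $W_0$. Replace the arrays by sums over disjoint sets of this kind. We may thus assume that all entries are divisible by $W_0$.

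Next pass to a subsequence on which, for each $i$, the equivalence relation on $[k]$ given by $\pi_i(v_{s,j})=\pi_i(v_{s',j})$ does not depend on $j$. Call it $\sim_i$. These reductions preserve the size bound and the dissociation hypothesis, and leave $r_1\gg_wr$ indices.

The \emph{supports} of a prime $p\mid W$, $p>w$, are the $dk^2$ sets
\[\{j:\ p\nmid\pi_i(v_{s,j}-v_{s',j})\},\qquad i\in[d],\quad s,s'\in[k].\]
Coincidences are likely when a support is small but nonempty, so we choose a set of indices on which this is rare. For a nonempty set $J$ of indices put
\[\Theta(J)=\sum_p\frac{\#\{\text{supports of $p$ that meet $J$}\}}p\leq\Theta_0:=2dk^2\log\log\log N.\]
Choose $J$ to maximize $\log|J|-w\Theta(J)$. Then $\log|J|\geq\log r_1-w\Theta_0$. For large $C$ this gives $|J|\geq\sqrt r$ and $\log|J|\geq w\Theta_0$.

Intersect all supports with $J$, and let $n_p$ be the least size of a nonempty support of $p$. A prime with no nonempty support cannot be a coincidence in the frame below, and we discard such primes. We claim that
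\begin{equation}\label{mass}
\sum_{p:\,n_p\leq y}\frac1p\leq\frac{2\log(4y)}w\qquad(y\geq1).
\end{equation}
If $y>|J|/2$, this follows from $\Theta_0\leq w^{-1}\log|J|$. Otherwise let $J'$ be a random subset of $J$ of size $\lfloor|J|/2y\rfloor\geq|J|/4y$. It misses any given support of size at most $y$ with probability at least $1/2$. By maximality, $\Theta(J)-\Theta(J')\leq w^{-1}\log(4y)$. Taking expectations proves \eqref{mass}.

Partition $J$ into sets $J_\al$, $\al\in[L]$, each of size at least $|J|/2L$; the partition is specified below. Let $I_\al$ be a uniformly random subset of $J_\al$ containing its least element. Let $y_{i,\al,s}=0$ if $s$ is the least member of its $\sim_i$-class, and otherwise let $y_{i,\al,s}$ be uniform on $G_0$. All these choices are independent. Define the frame by
\[\xi_\al=(I_\al,(y_{i,\al,s})_{i,s}),\qquad\tau_{i,\al}(\xi_\al,s)=y_{i,\al,s}+\sum_{j\in I_\al}\pi_i(v_{s,j}),\qquad\kappa_i=\kappa_i^\circ,\]
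and put $Y=(\log N)^B$. The $y_{i,\al,s}$ serve only to separate equivalent letters, and they vanish modulo $W$. Condition (F1) holds.

Consider (F2). If one of the two letters is not least in its class, the probability is $1/|G_0|\leq N^{-1/3}$. Otherwise the difference is a random subset sum of nonzero integers. It lies in $[-2N,2N]$, which contains at most two integers from each class modulo $N'$. In case (a) the probability is $O(|J_\al|^{-1/2})$, by the Erd\H os--Littlewood--Offord inequality \cite{E}. In case (b) it is $O(2^{-|J_\al|})$. All these bounds are at most $Y^{-1/\eta}$ when $C$ and $N$ are large.

We turn to (F3). By Fourier inversion and H\"older's inequality, a uniformly random subset sum of $m$ nonzero residues modulo $p$ takes any given value with probability at most
\[\frac1p\sum_{u=0}^{p-1}|\cos(\pi u/p)|^m\ll\frac1p+(1+m)^{-1/2}.\]
The difference $T_i(\xi,\si_1)-T_i(\xi,\si_2)$ vanishes identically modulo $p$, unless the support belonging to $(i,\si_1(\al),\si_2(\al))$ is nonempty for some $\al$. Therefore
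\begin{equation}\label{coin}
\Pr(p\text{ is a coincidence})\ll\frac1p+\sum_U\sum_\al(1+|U\cap J_\al|)^{-1/2},
\end{equation}
where $U$ runs over the nonempty supports of $p$.

Put $\ell_p=\min(n_p,p)$. If the elements of $J$ are assigned to the sets $J_\al$ uniformly and independently, the right side of \eqref{coin} has mean $O(\ell_p^{-1/2})$. Order the primes by increasing $\ell_p$. By Mertens' theorem and \eqref{mass},
\[\sum_{p'\prec p}\frac1{p'}\leq\log\log(3\ell_p)+O(1)+\frac{2\log(4\ell_p)}w.\]
So for large $w$ the exponential in \eqref{order} is $O(\ell_p^{1/4})$. The bound for $\EE e^{2C_0Z}-1$ given by \eqref{order} and \eqref{coin} thus has mean
\[\ll\sum_p\frac{\ell_p^{-1/4}}p\leq\sum_{p>w}p^{-5/4}+\sum_p\frac{n_p^{-1/4}}p\ll w^{-1/4},\]
where we used \eqref{mass} on dyadic ranges. With probability at least $1/2$, all the $J_\al$ have the required size. Hence we can fix an admissible partition with $\EE e^{2C_0Z}=1+O(w^{-1/4})$. For large $w$, Lemma \ref{host} and \eqref{chi} give (F3).

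Theorem \ref{finite} now yields a line with image in $A$. Let $\La$ be its wildcard set, and put $I=\bigcup_{\al\in\La}I_\al\neq\emptyset$. For $s\in[k]$, take the letter of $[k]^d$ whose $i$-th entry is the least member of the $\sim_i$-class of $s$, and let $x_s\in A$ be the corresponding point. Then
\[x_s-x_1\equiv\sum_{j\in I}(v_{s,j}-v_{1,j})\pmod{N'}.\]
In each coordinate the two sides differ by less than $3N\leq N'$, so they are equal. This proves the theorem.\qed

\begin{proof}[Proof of Corollary \ref{dil}]
We may assume $k\geq2$. Write $e=\{e_1,\ldots,e_k\}$ and $T=\FS(a_1,\ldots,a_r)$, and put $v_{s,j}=a_je_s$. Let $C'$ be the constant of Theorem \ref{IP}. If $r\geq(\log N)^{C'}$, apply case (a). Otherwise take a maximal dissociated subsequence, of length $r'$ say. Every $a_j$ is a combination of its terms with coefficients $0,\pm1$, so $|T|\leq(2r+1)^{r'}$. With $C=C'+2$ we get $r'\geq(\log\log N)^{C'}$, and case (b) applies.

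For the second statement, take a large $N$ for which $A\cap\PP_N^d$ is $\de$-dense, and consider the generators not exceeding $\sqrt N$. If there are at least $(\log N)^{C'}$ of them, apply case (a) to $\lceil(\log N)^{C'}\rceil$ of them. Otherwise they generate an IP set which contains $T\cap[1,\sqrt N]$ and has largest element $o(N)$, and the first statement applies. Removing finitely many points does not change the upper density of $A$, so there are infinitely many constellations.
\end{proof}

\subsection{Proof of Theorem \ref{HJ}.}
Let $\Gamma=\{0,\ldots,q-1\}$. We choose large constants $w$, $w_1$, $C_1$, $C$ in this order. Put $q_0=q^{w!}$, so that every prime $p\leq w$ divides $q_0(q_0-1)$.

By \eqref{thr} we have $\min(r,\sqrt H)\geq C$ and $H\geq\log n$. Choose a multiple $r_0$ of $q_0-1$ with
\[\frac{\min(r,\sqrt H)}{2C_1}\leq r_0\leq\frac{\min(r,\sqrt H)}{C_1},\qquad\text{and put}\quad P=\Big\lfloor\frac H{4Lr_0\,w!}\Big\rfloor.\]
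Then $P\geq\sqrt H$, $Lr_0\leq r$ and $Lr_0/P\ll_wC_1^{-2}$.

Divide $[Lr_0P]$ into $Lr_0$ intervals of length $P$, and give $r_0$ of them to each atom. Let $\xi_\al$ consist of one uniformly chosen element from each of its intervals, all choices being independent. Put
\[t_\al=\sum_{l\in\xi_\al}q_0^l,\qquad\tau_{i,\al}(\xi_\al,a)=at_\al.\]
Then $q_0(q_0-1)$ divides $t_\al$. The selected digit positions $l\cdot w!$ lie in $[1,H/4]$. For uniform $z\in G$, the digits in this range are uniform, independent of each other, and independent of $z$ modulo $W$. Hence
\[\kappa_i(\xi,z)=q^{Lr_0}\,\1_{\{\text{the selected digits of $z$ are }0\}}\,\kappa_i^\circ(\xi,z)\]
is a density, and (F1) holds with $Y=q^{Lr_0}(\log N)^B$.

For $a\neq a'$, the residue of $(a-a')t_\al$ modulo $N'$ determines $\xi_\al$. So the probability in (F2) is at most $P^{-r_0}\leq H^{-r_0/2}$. For large $n$ we have $H^{1/4}\geq q^{L/\eta}$, and \eqref{thr} gives $H^{r_0/4}\geq n^{C/(8C_1)}\geq(\log N)^{B/\eta}$. This proves (F2).

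Let $n_0$ be the number of intervals in which $\xi$ and $\xi'$ select the same element. The digit condition multiplies each $I_l$ in \eqref{chi} by $q^{n_0}$. By Lemma \ref{host},
\[\EE\prod_lI_l\leq e^{C_0/w}(\EE q^{2Kn_0})^{1/2}(\EE e^{2C_0Z})^{1/2}.\]
Here $\EE q^{2Kn_0}\leq\exp(q^{2K}Lr_0/P)$, which is as close to $1$ as we wish when $C_1$ is large. For (F3) it remains to make the right side of \eqref{order} small.

Primes dividing $q_0(q_0-1)$ are never coincidences. Any other prime is larger than $q$, and is a coincidence with probability $O(\omega_p)$, where
\[\omega_p=\max_{\al,h}\Pr(t_\al\equiv h\bmod p).\]
Consecutive powers of $q_0$ differ modulo such a prime. So every nontrivial Fourier coefficient of a single summand of $t_\al$ has modulus at most $1-c_p$, for some $c_p>0$ depending only on $p$. Since $r_0\geq C/(2C_1)$ is large, we get $\omega_p\leq2/p$ for $p\leq w_1$.

Now let $w_1<p\leq\log N$. Fix an integer $m\geq4C_0+4$, and put $\ell=\lfloor\frac12\sqrt{\log p}\rfloor$. Then $\ell\leq P$, and $mq_0^\ell<p$ if $w_1$ is large. Condition on all but $2m$ of the summands of $t_\al$. The law of each remaining exponent is at most twice a mixture of uniform laws on intervals of length $\ell$. On such an interval the summand is $cq_0^l$, with $p\nmid c$ and $l$ uniform in $[\ell]$. Fourier inversion and H\"older's inequality give
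\[\omega_p\ll\Pr\big(q_0^{l_1}+\cdots+q_0^{l_m}\equiv q_0^{l_1'}+\cdots+q_0^{l_m'}\bmod p\big),\]
with all exponents independent and uniform in $[\ell]$. Both sides are less than $p$, so this congruence is an equality. An integer has $O_m(1)$ representations as a sum of $m$ powers of $q_0$, as one sees by removing the largest term and using induction. Thus $\omega_p\ll\ell^{-m}\ll(\log p)^{-m/2}$.

With the usual ordering of the primes, \eqref{order} becomes
\[\EE e^{2C_0Z}-1\ll\sum_{p>w}\frac{(\log p)^{2C_0}}{p^2}+\sum_{p>w_1}\frac1{p(\log p)^2}.\]
This is small for large $w$ and $w_1$, and (F3) follows.

Theorem \ref{finite} gives a line with image in $A$; let $\La$ be its wildcard set. The selected digits of each $z_i$ are zero and $q^{\lceil n/2\rceil}\mid N'$, so adding $T_i(\xi,\si)$ causes no carry and no reduction modulo $N'$. The image is therefore a combinatorial line in base $q$. It has $|\La|r_0\leq r$ wildcards, all in positions at most $H/4$.\qed

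\subsection{Proof of Proposition \ref{sharp}.}
We use two standard sieve bounds \cite{HR}. Uniformly for $1\leq t\leq N$,
\begin{equation}\label{ub}
\#\{y\leq N:\ y+st\in\PP\text{ for }0\leq s<k\}\ll_k\frac{N(\log\log N)^k}{(\log N)^k}.
\end{equation}
Also, by the Brun--Titchmarsh inequality, a residue class to a modulus $m\leq\sqrt N$ contains $O(|\PP_N|/\varphi(m))$ elements of $\PP_N$.

In case (i), delete from $\PP_N^d$ every $x$ such that $x+te\subs\PP^d$ for some $t\leq r$. By \eqref{ub}, the proportion deleted is $O(r(\log\log N)^{dk}(\log N)^{-d(k-1)})$, which tends to zero.

In case (ii), the subset sums $|I|+W\sum_{j\in I}2^j$ are distinct since $r<W$, and they are at most $\sqrt N$. Each nonempty one is congruent modulo $W$ to some $l\in[r]$. Among the reduced classes $y$ modulo $W$, those for which all of $y,y+l,\ldots,y+(k-1)l$ are reduced have proportion
\[\prod_{p\mid W,\ p\nmid l}\frac{1-\min(k,p)/p}{1-1/p}\ll_k\Big(\frac l{\varphi(l)\log\log N}\Big)^{k-1}.\]
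For each $l\in[r]$, delete the points all of whose coordinates lie in these classes. Delete also the points with a coordinate at most $\log N$. No constellation of the required kind remains. By the Brun--Titchmarsh inequality and the bound $l/\varphi(l)\ll\log(2l)$, the first deletion removes a proportion $O(r(\log2r)^{dk}(\log\log N)^{-d(k-1)})$. This tends to zero, as does the proportion removed by the second.

For the last assertion, let $B_1\geq1$ be large in terms of $q$ and $\de$, and put $c=1/(8B_1)$. If $r\leq\sqrt H$, there are at most $H^{2r}\leq\sqrt n$ possible wildcard sets.

If $r>\sqrt H$, then $H\leq n/2$. Keep only those $x\in\PP_N^d$ for which the last $H$ digits of $x_1$ have sum within $B_1\sqrt H$ of $(q-1)H/2$. By the inequalities of Chebyshev and Brun--Titchmarsh, this removes a proportion $O_q(B_1^{-2})$, which is less than $(1-\de)/2$. Along a line this digit sum changes in steps of $|I|$, so $|I|\leq2B_1\sqrt H$. The number of possible wildcard sets is again at most $H^{4B_1\sqrt H}\leq\sqrt n$.

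In either case, delete every $x$ such that $x_1+t$ is prime for one of the at most $\sqrt n$ remaining values of $t$. By \eqref{ub} with $k=2$, the proportion deleted tends to zero, and no admissible line is left.\qed

\section{Appendix: The correlation condition.}

We keep the notation of Section \ref{small}. The following is the usual Goldston--Y\i ld\i r\i m computation with a smooth cutoff, as in \cite[Appendix D]{GT2}. No singular series appears, because $W$ contains all primes up to $(\log N)/10$. Here $o(1)$ refers to $N\to\infty$ with $K$ fixed.

\begin{prop}\label{corr}
Let $\nu$ be given by \eqref{nu}. There is $B=B(K)$ such that, uniformly in $l\leq K$ and $h_1,\ldots,h_l\in G$, the average $\EE(\prod_j\nu(h_j+y):y\in G_0)$ is at most $(\log N)^B$ for large $N$. It equals $1+o(1)$ if the $h_j$ are distinct.
\end{prop}

\begin{proof}
Write $y=W'y'$ with $1\leq y'\leq N'/W'$. This range splits into at most $K+1$ intervals, on each of which $h_j+y$ is represented in $[N']$ by $W'y'+h_j'$, for fixed integers $|h_j'|\leq N'$. These integers are distinct if the $h_j$ are.

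Write $\chi(v)=\int\psi(t)e^{-(1+it)v}dt$ with $\psi$ rapidly decreasing. Put $s_j=(1+it_j)/\log R$ and $s_j'=(1+it_j')/\log R$. Expand the squares in \eqref{nu}, and count $y'$ in residue classes. All divisors are at most $R$ and coprime to $W'$, so the total error is $O(R^{2K}(\log R)^KW'/N')=o(1)$. The main term on each interval is its relative length times
\begin{equation}\label{main}
\Big(\frac{\varphi(W)\log R}{c_\chi W}\Big)^l\int\prod_{p\nmid W}E_p\ \prod_{j=1}^l\psi(t_j)\psi(t_j')\,dt_j\,dt_j',
\end{equation}
where
\[E_p=\EE\Big(\prod_{j=1}^l(1-p^{-s_j}\1_{p\mid y+h_j'})(1-p^{-s_j'}\1_{p\mid y+h_j'}):\ y\in\Z/p\Z\Big).\]
Always $E_p=1+O_K(p^{-1-1/\log R})$, so the Euler product is at most $(\log R)^{O_K(1)}$ in absolute value. This proves the upper bound. It also lets us restrict \eqref{main} to $|t_j|,|t_j'|\leq\sqrt{\log R}$, with error $o(1)$.

Suppose now that $\Delta=\prod_{j<j'}(h_j'-h_{j'}')\neq0$. For $p\nmid\Delta$ the conditions $p\mid y+h_j'$ are mutually exclusive. Hence for all $p\nmid W$,
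\[E_p=\big(1+O_K(p^{-2}+p^{-1}\1_{p\mid\Delta})\big)\prod_{j=1}^l\frac{(1-p^{-1-s_j})(1-p^{-1-s_j'})}{1-p^{-1-s_j-s_j'}}.\]
The integer $\Delta$ has $O_K(\log N/\log\log N)$ prime factors above $(\log N)/10$, so the product of the error factors is $1+o(1)$.

For $\Re s>0$ and $|s|\ll(\log R)^{-1/2}$, the pole of $\zeta$ and the bound $\sum_{p\mid W}(\log p)/p\ll\log\log N$ give
\[\prod_{p\nmid W}(1-p^{-1-s})=(1+o(1))\frac W{\varphi(W)}\,s.\]
Therefore \eqref{main} equals $o(1)$ plus the $l$-th power of
\[\frac1{c_\chi}\iint\psi(t)\psi(t')\frac{(1+it)(1+it')}{2+it+it'}\,dt\,dt'=\frac1{c_\chi}\int_0^\infty\chi'(v)^2\,dv=1.\qedhere\]
\end{proof}

\end{document}
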